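\documentclass[a4paper,12pt]{article}
\usepackage[british]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On Symplectic Spinors and a Lichnerowicz--Obata Theorem for Kinetic Fokker--Planck Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
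\maketitle

\begin{abstract}
We prove that, for every value of the friction, the kinetic Langevin equation in a uniformly convex potential converges to equilibrium in $L^2$ at least at the rate of the harmonic oscillator. No upper bound on the Hessian is needed, and the result holds on complete manifolds with a positive lower bound on the Bakry--\'Emery tensor. We prove likewise that, under a positive lower Ricci bound, kinetic Brownian motion is slowest on the round sphere. We find the best multiplicative constant above the critical friction and describe the equality cases. We give two-sided bounds for the low eigenvalues in terms of those of the Laplacian.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the speed at which a kinetic diffusion reaches equilibrium. We approach it through symplectic spinors, and recall below the little that is needed about them.

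For reversible diffusions the answer is classical. Lichnerowicz \cite{Lich} and Obata \cite{Obata} showed that a positive lower bound on the Ricci curvature makes the round sphere the slowest manifold for the heat equation. Bakry and \'Emery \cite{BE} showed that, in the presence of a potential $V$ with $\Ric+\nabla^2V\ge\kappa>0$, the slowest space is the Gaussian line. The kinetic Langevin equation
\[
dx=v\,dt,\qquad dv=-\nabla V(x)\,dt-\gamma v\,dt+\sqrt{2\gamma}\,dW
\]
has a generator which is neither elliptic nor normal, and their arguments do not apply to it. For $V=\kappa x^2/2$ it can be solved explicitly \cite{Risken,GM}, and its rate of decay is
\begin{equation}\label{eq:nu}
\nu_\kappa=\Re\frac{\gamma-\sqrt{\gamma^2-4\kappa}}{2}.
\end{equation}
The problem we settle is whether this rate holds for every potential with $\nabla^2V\ge\kappa$.

Explicit rates for general potentials were given by H\'erau and Nier \cite{HerN}, Villani \cite{Vil}, Dolbeault, Mouhot and Schmeiser \cite{DMS} and Baudoin \cite{Bau}. They involve upper bounds on derivatives of $V$. So does the coupling method of \cite{DRD}, where the friction must be large compared with the Hessian. Building on \cite{AAMN}, Cao, Lu and Wang \cite{CLW} obtained the right order of magnitude: for convex $V$ with Poincar\'e gap $\lambda_1$ and a suitable friction, the rate is at least a universal multiple of $\sqrt{\lambda_1}$. Explicit values of this multiple were given in \cite{EL,FLL}, and they fall short of the harmonic value. As far as we know, the rate (\ref{eq:nu}) had not been established under convexity alone.

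The same question arises for kinetic Brownian motion, in which the speed is constant and only the direction diffuses. Explicit rates were found by Baudoin and Tardif \cite{BT}. The exact rate was identified in the limit of large noise, by Kolb, Weich and Wolf \cite{KWW} on surfaces of constant curvature and by Ren and Tao \cite{RT} in general.

Our starting point is the treatment of Habermann's symplectic Dirac operator \cite{Hab} by Cahen, Gutt, La Fuente Gravy and Rawnsley \cite{CGLR}. They grade spinor fields by polynomial degree and split the operator into a part $D'$ which raises the degree and its adjoint $D''$, the commutator of the two being of Laplace type. They then solve the Dirac equation degree by degree. The transport term of a kinetic equation is an operator of the same kind, and the friction term depends only on the degree. In kinetic theory this grading is the Hermite expansion \cite{Risken}; on the sphere bundle it is that of Guillemin and Kazhdan \cite{GK}. It turns out that the parity of the degree controls the non-real spectrum, whilst the commutator in degree one controls the real spectrum, and that neither step loses anything on the model spaces.

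Section \ref{sec:spin} sets up the two kinetic operators, both denoted by $K$. Section \ref{sec:parity} makes no curvature assumption. Theorem \ref{thm:gap} shows there that a spectral gap $\nu\le\gamma/2$ implies, on functions of mean zero,
\[
\|e^{-tK}\|\le\min\Bigl\{\frac{\gamma}{\gamma-2\nu},\,1+\gamma t\Bigr\}\,e^{-\nu t}
\]
in every dimension and for every potential. Theorem \ref{thm:main} proves that one can take $\nu=\nu_\kappa$ under the curvature bound, and replaces $1+\gamma t$ by a constant when $\gamma<2\sqrt\kappa$. Proposition \ref{prop:sharp} shows that the rate is optimal for every $\gamma$, and that the constant is optimal for $\gamma>2\sqrt\kappa$. Theorem \ref{thm:obata} is the analogue of Obata's theorem.

Theorem \ref{thm:general} allows curvature bounds of either sign. For convex potentials it gives the rate $\sqrt{\lambda_1/3}$. We do not know whether this is optimal, but it cannot be raised above $\sqrt{\lambda_1/2}$. Theorem \ref{thm:eig} locates every eigenvalue below $\gamma/2$. It gives an explicit form, on functions, to the convergence of the kinetic spectrum to that of the Laplacian proved in \cite{BL,RT}.

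Several ingredients are borrowed. Reversal of the velocity was used by Bismut and Lebeau \cite{BL} and by H\'erau, Hitrik and Sj\"ostrand \cite{HHS} to show that small eigenvalues are real in asymptotic regimes. Proposition \ref{prop:nonreal} and the variational principle of Section \ref{sec:eig} are instances of general facts about operators which are self-adjoint for an indefinite form \cite{Tre,LS}; we prove what we use. The test function in Lemma \ref{lem:key} is the usual one in $L^2$ hypocoercivity \cite{DMS,CLW}. The closest earlier argument we know is the estimate of $K^{-1}$ by Bernard, Fathi, Levitt and Stoltz \cite{BFLS}.

\section{The transport operator as a Dirac operator}\label{sec:spin}

\subsection{Spinor fields and their degree}

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n\ge1$, without boundary. Let $V$ be a smooth function such that $\mu=e^{-V}\mathrm{vol}_g$ is a probability measure. The operator
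\[
L\phi=-\Tr\nabla^2\phi+d\phi(\nabla V)
\]
is non-negative and essentially self-adjoint on $C_c^\infty(M)\subset L^2(\mu)$, and its kernel consists of the constants. We denote by $\lambda_1\ge0$ the bottom of its spectrum on the orthogonal complement of the constants.

We treat two phase spaces $X$ together.
\begin{itemize}
\item[(G)] \emph{The Gaussian case.} Here $X=TM$, each fibre carries the standard Gaussian measure, and $N=-\Delta_v+v\cdot\nabla_v$. The eigenvalues of $N$ are $n_k=k$, $k\ge0$, and its eigenfunctions are the Hermite polynomials of degree $k$.
\item[(S)] \emph{The spherical case.} Here $M$ is compact, $n\ge2$ and $V$ is constant. We put $X=\{v\in TM\mid |v|^2=n\}$, with the uniform probability measure on each fibre. The operator $N$ is the fibre Laplacian, scaled so that its eigenvalue on spherical harmonics of degree $k$ is $n_k=k(k+n-2)/(n-1)$.
\end{itemize}
In both cases $X$ carries the probability measure defined by $\mu$ and the fibre measures, and
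\begin{equation}\label{eq:nk}
n_0=0,\qquad n_1=1,\qquad n_k\ge2\quad\text{for }k\ge2.
\end{equation}
Every $u\in L^2(X)$ is the orthogonal sum of its components $u_k$ of degree $k$. We view $u_0$ as a function on $M$.

\begin{remark}
The symplectic vector bundle $TM\oplus T^*M$ has structure group $O(n)\subset U(n)$, which lifts to $Mp^{\mathrm c}$. It therefore has a bundle of symplectic spinors, modelled on Fock space as in \cite{CGLR}. The Segal--Bargmann transform identifies its $L^2$ sections with $L^2(X)$ in case (G), and preserves the degree. Multiplication by a coordinate $v_i$ corresponds, up to a constant factor, to a Clifford multiplication.
\end{remark}

\begin{definition}
The \emph{parity} is the unitary involution $(Pu)(x,v)=u(x,-v)$. It equals $(-1)^k$ in degree $k$. We write $P_\pm=\frac12(1\pm P)$ and $u_\pm=P_\pm u$.
\end{definition}

\subsection{The operators $D'$ and $D''$}

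Let $\nabla_i$ be the horizontal derivatives in an orthonormal frame. The \emph{transport operator} is the vector field
\[
D=\sum_i v_i\nabla_i-\nabla V\cdot\nabla_v
\]
on $X$. It preserves the measure, so it is formally skew-adjoint, and it anticommutes with $P$. It splits as
\[
D=D'-D'',
\]
where $D'$ raises the degree by one and $D''$ is its formal adjoint. In case (G) this follows on writing $v_i=\partial_{v_i}^*+\partial_{v_i}$ as the sum of a creation and an annihilation operator, and $D'=\sum\partial_{v_i}^*\nabla_i$. For case (S) see \cite{GK}. For a smooth function $\phi$ on $M$, direct computation gives in both cases
\begin{equation}\label{eq:low}
\begin{gathered}
D\phi=D'\phi=d\phi(v),\qquad D'^2\phi=\nabla^2\phi(v,v)-\Tr\nabla^2\phi,\\
DD'\phi=D'^2\phi-L\phi .
\end{gathered}
\end{equation}

\begin{definition}
Let $\kappa\in\R$. We say that the \emph{curvature condition} $(R_\kappa)$ holds if $\Ric+\nabla^2V\ge\kappa g$ in case (G), and if $\Ric\ge\frac{n-1}{n}\kappa g$ in case (S).
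\end{definition}

\begin{lemma}\label{lem:bochner}
Assume $(R_\kappa)$. The maps $\phi\mapsto D'\phi$ and $\phi\mapsto D'^2\phi$ extend continuously from $C_c^\infty(M)$ to $\Dom L$, and
\begin{equation}\label{eq:bochner}
\|D'\phi\|^2=\ip{L\phi}{\phi},\qquad
\|D'^2\phi\|^2\le2\bigl(\|L\phi\|^2-\kappa\ip{L\phi}{\phi}\bigr).
\end{equation}
In particular $\lambda_1\ge\kappa$.
\end{lemma}

\begin{proof}
Since $C_c^\infty(M)$ is a core for $L$, it is enough to prove (\ref{eq:bochner}) there. The first identity holds because the fibre mean of $v_iv_j$ is $\delta_{ij}$. For the second we use Bochner's formula
\[
\|\nabla^2\phi\|^2=\|L\phi\|^2-\int_M(\Ric+\nabla^2V)(\nabla\phi,\nabla\bar\phi)\,d\mu .
\]
(In case (G) this is the formula $[D'',D']=\nabla^*\nabla-\Ric-\nabla^2V$ for the commutator in degree one, evaluated on $D'\phi$.) In case (G) the Gaussian fourth moments give $\|D'^2\phi\|^2=2\|\nabla^2\phi\|^2$, and we are done. In case (S) the fourth moments of the sphere give
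\[
\|D'^2\phi\|^2=\frac{2n}{n+2}\Bigl(\|\nabla^2\phi\|^2-\frac1n\|L\phi\|^2\Bigr)
\le\frac{2(n-1)}{n+2}\bigl(\|L\phi\|^2-\kappa\ip{L\phi}{\phi}\bigr).
\]
The last bracket is thus non-negative, and (\ref{eq:bochner}) follows. Finally $\|L\phi\|^2\ge\kappa\ip{L\phi}{\phi}$ shows that $L$ has no spectrum in $(0,\kappa)$.
\end{proof}

\subsection{Definition of the kinetic Fokker--Planck operator}

Fix a friction $\gamma>0$ and put $c=\gamma/2$.

\begin{definition}
The \emph{kinetic Fokker--Planck operator} $K$ is the closure in $L^2(X)$ of $\gamma N-D$, defined on $C_c^\infty(X)$.
\end{definition}

Thus $-K$ is the generator of the Langevin equation in case (G), and of kinetic Brownian motion in case (S). The next lemma is standard, and we follow the proof given for $\R^n$ in \cite{HelN}.

\begin{lemma}\label{lem:closure}
The operator $K$ is maximal accretive and $K^*=PKP$. Its domain consists of all $u\in L^2(X)$ for which the distribution $(\gamma N-D)u$ lies in $L^2(X)$. For $u\in\Dom K$,
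\begin{equation}\label{eq:energy}
\Re\ip{Ku}{u}=\gamma\|N^{1/2}u\|^2=\gamma\sum_kn_k\|u_k\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Equation (\ref{eq:energy}) holds on $C_c^\infty(X)$ and passes to the closure. Let $u$ be orthogonal to the range of $1+K$; we may take $u$ real. Then $(1+\gamma N+D)u=0$. The vertical vector fields, $D$ and their brackets span $TX$, so $u$ is smooth by H\"ormander's theorem \cite{Hor}. In case (S) we pair the equation with $u$ and get $u=0$.

In case (G) we pair it with $\chi^2u$, where $\chi=\alpha(x)\beta(|v|/R)$, the cut-off functions $\alpha,\beta$ have compact support and values in $[0,1]$, and $\beta=1$ near $0$. For fixed $\alpha$ this gives
\begin{align*}
E:=\|\chi u\|^2+\gamma\|\nabla_v(\chi u)\|^2
&=\gamma\|u\nabla_v\chi\|^2+\int_Xu^2\chi\,D\chi\\
&\le\|d\alpha\|_\infty\|u\|\,\bigl\||v|\chi u\bigr\|+O(1/R).
\end{align*}
Gaussian integration by parts gives $\||v|w\|^2\le2n\|w\|^2+4\|\nabla_vw\|^2$. Hence $E\le C_{n,\gamma}\|d\alpha\|_\infty^2\|u\|^2+O(1/R)$. We let $R\to\infty$, and then $\alpha\to1$ with $\|d\alpha\|_\infty\to0$, which is possible by completeness. Again $u=0$.

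So $K$ is maximal accretive. The operator $PKP$ is the closure of $\gamma N+D$ and is contained in $K^*$. Since $1+PKP$ is surjective and $1+K^*$ is injective, they are equal. The description of the domain is the identity $K=(PKP)^*$.
\end{proof}

In particular $K1=K^*1=0$. \textbf{From now on all operators are restricted to the space $\HH\subset L^2(X)$ of functions of mean zero.} The space $\CC=\{u-\int u\mid u\in C_c^\infty(X)\}$ is a core for $K$ and for $K^*$ on $\HH$. The operators $KP$ and $PK$ are self-adjoint.

\section{Spectrum and decay for an arbitrary metric and potential}\label{sec:parity}

\subsection{The non-real spectrum}

By (\ref{eq:nk}) we have $N\ge P_-$, so (\ref{eq:energy}) gives
\begin{equation}\label{eq:parity}
\Re\ip{(K-c)u}{u}\ge-c\,\ip{Pu}{u},\qquad u\in\Dom K,
\end{equation}
with equality if and only if $u=u_0+u_1$.

\begin{proposition}\label{prop:nonreal}
If $\Re z<c$ and $\Im z\ne0$, then $K-z$ is invertible and
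\[
\|(K-z)^{-1}\|\le\frac{1+c/|\Im z|}{c-\Re z}.
\]
\end{proposition}

\begin{proof}
Let $w=(K-z)u$. As $PK$ is self-adjoint, the imaginary part of $\ip{w}{Pu}$ gives
\begin{equation}\label{eq:neutral}
|\Im z|\,|\ip{Pu}{u}|\le\|w\|\,\|u\|.
\end{equation}
By (\ref{eq:parity}), $(c-\Re z)\|u\|^2\le\|w\|\|u\|+c\ip{Pu}{u}$. Together these give the stated lower bound for $K-z$. The same bound holds for its adjoint $P(K-\bar z)P$, so $K-z$ is invertible.
\end{proof}

\subsection{From the spectral gap to the norm of the semigroup}

The spectrum of a non-normal operator does not in general bound its semigroup. Here it does, by a doubling argument like the one which shows that the norm of a self-adjoint operator is its spectral radius. Put
\[
U_t=e^{ct}e^{-tK},\qquad \Phi(t)=\|U_t\|.
\]
Since $U_t^*=PU_tP$, we have
\begin{equation}\label{eq:double}
\ip{PU_tu}{U_tu}=\ip{PU_{2t}u}{u}.
\end{equation}
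For $u\in\Dom K$, equations (\ref{eq:parity}) and (\ref{eq:double}) give $\frac{d}{dt}\|U_tu\|^2\le2c\,\Phi(2t)\|u\|^2$. Integrating, we obtain

\begin{lemma}\label{lem:double}
For all $t\ge0$, $\displaystyle\Phi(t)^2\le1+c\int_0^{2t}\Phi(s)\,ds$.
\end{lemma}

Below, $\sinh(\delta t)/\delta$ means $t$ when $\delta=0$.

\begin{theorem}\label{thm:gap}
Let $0<\nu\le c$ and $\delta=c-\nu$. If $K$ has no spectrum in the real interval $[0,\nu)$, then its spectrum lies in $\Re z\ge\nu$ and, for all $t\ge0$,
\begin{equation}\label{eq:gap}
\|e^{-tK}\|\le e^{-ct}\Bigl(e^{-\delta t}+\gamma\,\frac{\sinh\delta t}{\delta}\Bigr)
\le\min\Bigl\{\frac{\gamma}{\gamma-2\nu},\,1+\gamma t\Bigr\}\,e^{-\nu t}.
\end{equation}
\end{theorem}

\begin{proof}
The statement on the spectrum follows from accretivity and Proposition \ref{prop:nonreal}. Fix $\nu'<\nu$. The resolvent is bounded on $\Re z\le\nu'$: by accretivity where $\Re z\le-1$, by Proposition \ref{prop:nonreal} where $|\Im z|\ge1$, and by compactness elsewhere. By the Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}, such a bound on a Hilbert space implies $\|e^{-tK}\|=O(e^{-\nu't})$. Therefore
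\begin{equation}\label{eq:growth}
\limsup_{t\to\infty}\,t^{-1}\log\Phi(t)\le\delta .
\end{equation}

Let $m(t)=e^{-\delta t}+2c\sinh(\delta t)/\delta$. For $\delta>0$ we have $m(t)=Ae^{\delta t}-(A-1)e^{-\delta t}$ with $A=c/\delta\ge1$. Hence $m(t)\ge e^{\delta t}$ and
\[
m(t)^2-1-c\int_0^{2t}m(s)\,ds=(A-1)(1-e^{-2\delta t})\ge0 .
\]
Both inequalities persist for $\delta=0$ by continuity.

Put $r(t)=\sup_{0\le s\le t}\Phi(s)/m(s)$. Then $r\ge1$, and $t^{-1}\log r(t)\to0$ by (\ref{eq:growth}). For $s\le t$, Lemma \ref{lem:double} gives
\[
\Phi(s)^2\le r(2t)\Bigl(1+c\int_0^{2s}m\Bigr)\le r(2t)\,m(s)^2 .
\]
So $r(t)^2\le r(2t)$, and $\log r(t)\le2^{-j}\log r(2^jt)$ for all $j$. The right-hand side tends to $0$, whence $\Phi\le m$. This is the first inequality in (\ref{eq:gap}). The second holds because
\[
e^{-\delta t}m(t)=e^{-2\delta t}+\frac c\delta\bigl(1-e^{-2\delta t}\bigr)
\]
is at most $c/\delta$ and at most $1+2ct$.
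\end{proof}

\section{Kinetic Fokker--Planck operators under a curvature bound}

Throughout this section we assume $(R_\kappa)$ for some $\kappa\in\R$.

\subsection{The equation in degree one}

It remains to locate the real spectrum. The component of degree one of $Du$ is $y=D'u_0-D''u_2$. By (\ref{eq:low}), for $u\in\CC$ it satisfies
\begin{equation}\label{eq:weak}
\ip{y}{D'\phi}=\ip{u_0}{L\phi}-\ip{u_2}{D'^2\phi}\qquad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
By continuity (\ref{eq:weak}) holds for every $u\in\Dom K$, with $y=\gamma u_1-(Ku)_1$.

For $\lambda>0$ let $\HH_\lambda$ be the space of those $u\in\HH$ for which $u_0$ lies in the spectral subspace of $L$ corresponding to $[\lambda,\infty)$. If $\lambda\le\lambda_1$ then $\HH_\lambda=\HH$.

\begin{lemma}\label{lem:key}
Let $u\in\HH_\lambda$ and $y\in L^2(X)$ satisfy (\ref{eq:weak}). For all $p,q>0$,
\[
\|u_0\|^2\le\Gamma\,\Bigl(\frac1p\|y\|^2+q\|u_2\|^2\Bigr),\qquad
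\Gamma=\max\Bigl\{\frac2q,\ \frac p\lambda+\frac{2(\lambda-\kappa)}{q\lambda}\Bigr\}.
\]
\end{lemma}

\begin{proof}
We may assume $u_0\neq0$. By Lemma \ref{lem:bochner}, equation (\ref{eq:weak}) extends to $\phi\in\Dom L$. Take $\phi=L^{-1}u_0$. Then $\ip{L\phi}{\phi}=\theta\|u_0\|^2$ with $0\le\theta\le1/\lambda$. The Cauchy--Schwarz inequality and (\ref{eq:bochner}) give
\begin{align*}
\|u_0\|^4&=\bigl|\ip{y}{D'\phi}+\ip{u_2}{D'^2\phi}\bigr|^2\\
&\le\Bigl(\frac1p\|y\|^2+q\|u_2\|^2\Bigr)\Bigl(p\theta+\frac{2(1-\kappa\theta)}q\Bigr)\|u_0\|^2 .
\end{align*}
The second factor is affine in $\theta$, and $\Gamma$ is the larger of its values at $0$ and $1/\lambda$.
\end{proof}

We shall need to shift the even and odd parts separately. For $a,b\in\R$ put
\[
K_{a,b}=K-aP_+-bP_- ,
\]
so that $K_{z,z}=K-z$. The operator $K_{a,b}P$ is self-adjoint.

\begin{proposition}\label{prop:real}
Let $\lambda>0$, $a<2\gamma/3$ and $b<\gamma$, and suppose that
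\begin{equation}\label{eq:cond}
a(\gamma-b)<\kappa+\frac{2\gamma-3a}{2\gamma-a}\,(\lambda-\kappa).
\end{equation}
Then there is an $\varepsilon>0$ with $\|K_{a,b}u\|\ge\varepsilon\|u\|$ on $\Dom K\cap\HH_\lambda$. If $\lambda\le\lambda_1$, then $K_{a,b}$ is invertible.
\end{proposition}

\begin{proof}
Put $p=\gamma-b$ and $q=2\gamma-a$. The condition $a<2\gamma/3$ means $2a/q<1$, and (\ref{eq:cond}) means $ap+2a(\lambda-\kappa)/q<\lambda$. Hence $a\Gamma<1$.

Suppose that $u$ runs through a sequence of unit vectors of $\Dom K\cap\HH_\lambda$ along which $w=K_{a,b}u$ tends to $0$. By (\ref{eq:nk}) and (\ref{eq:energy}), the real part of $\ip{w}{u}$ gives
\begin{equation}\label{eq:seq}
p\|u_-\|^2+q\|u_+-u_0\|^2\le a\|u_0\|^2+o(1).
\end{equation}
Equation (\ref{eq:weak}) holds with $y=pu_1-w_1$, so Lemma \ref{lem:key} gives
\[
\|u_0\|^2\le\Gamma\bigl(p\|u_1\|^2+q\|u_2\|^2\bigr)+o(1)\le a\Gamma\|u_0\|^2+o(1).
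\]
Thus $u_0\to0$, and then $u\to0$ by (\ref{eq:seq}), a contradiction. If $\lambda\le\lambda_1$, the self-adjoint operator $K_{a,b}P$ satisfies the same lower bound on its whole domain, so it is invertible.
\end{proof}

\subsection{The rate of decay}

For $\lambda>0$ with $\lambda\ge\kappa$, consider the function
\[
F_\lambda(z)=\kappa+\frac{2\gamma-3z}{2\gamma-z}\,(\lambda-\kappa)-z(\gamma-z),\qquad 0\le z\le c .
\]
It decreases strictly from $F_\lambda(0)=\lambda$ to $F_\lambda(c)=\frac13(\lambda+2\kappa)-c^2$. If $\lambda_1>0$, then by Proposition \ref{prop:real} the operator $K-z$ is invertible wherever $F_{\lambda_1}(z)>0$. Theorem \ref{thm:gap} now gives

\begin{theorem}\label{thm:general}
Assume $(R_\kappa)$ with $\kappa\in\R$, and $\lambda_1>0$. Let $\nu=\gamma/2$ if $\gamma^2\le\frac43(\lambda_1+2\kappa)$, and let $\nu$ be the zero of $F_{\lambda_1}$ otherwise. Then (\ref{eq:gap}) holds. In particular, for $\kappa=0$ and $\gamma=2\sqrt{\lambda_1/3}$,
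\[
\|e^{-tK}\|\le(1+\gamma t)\,e^{-t\sqrt{\lambda_1/3}} .
\]
\end{theorem}

We come to the main result.

\begin{theorem}\label{thm:main}
Assume $(R_\kappa)$ with $\kappa>0$, in case (G) or in case (S). For every $\gamma>0$ the spectrum of $K$ lies in $\Re z\ge\nu_\kappa$, with $\nu_\kappa$ given by (\ref{eq:nu}). Moreover, for all $t\ge0$:
\begin{itemize}
\item[(i)] if $\gamma>2\sqrt\kappa$, then $\displaystyle\|e^{-tK}\|\le\frac{\gamma}{\sqrt{\gamma^2-4\kappa}}\,e^{-\nu_\kappa t}$;
\item[(ii)] if $\gamma\le2\sqrt\kappa$, then $\|e^{-tK}\|\le(1+\gamma t)\,e^{-\gamma t/2}$;
\item[(iii)] if $\gamma<2\sqrt\kappa$, then $\|e^{-tK}\|\le C\,e^{-\gamma t/2}$, where
\[
C=\frac{1+\sqrt{1+8B}}2,\qquad B=\max\Bigl\{4,\ \frac{2\sqrt\kappa}{2\sqrt\kappa-\gamma}\Bigr\}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Since $\lambda_1\ge\kappa$, we may take $\lambda=\kappa$ in Proposition \ref{prop:real}. Thus
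\begin{equation}\label{eq:inv}
K_{a,b}\text{ is invertible whenever}\quad a<2\gamma/3,\quad b<\gamma,\quad a(\gamma-b)<\kappa .
\end{equation}
This applies to $a=b\in[0,\nu_\kappa)$. Theorem \ref{thm:gap} gives the statement on the spectrum, (i) and (ii).

For (iii) we construct a Lyapunov functional from the self-adjoint operator $H=(K-c)P$. Let $a_*=\min\{\sqrt\kappa,2\gamma/3\}$, which exceeds $c$. By (\ref{eq:inv}),
\[
H-h=K_{c+h,\,c-h}\,P
\]
is invertible for $0\le h<a_*-c$. So $H^{-1}$ is bounded and $H^{-1}\le(a_*-c)^{-1}$.

To bound $H^{-1}$ from below, let $R>0$ and $Z=RP_++cP_-$. By (\ref{eq:inv}) again,
\[
H+\tau Z=K_{c-\tau R,\,c+\tau c}\,P
\]
is invertible for $0\le\tau<1$. Hence so is $1+\tau Z^{1/2}H^{-1}Z^{1/2}$. The bounded self-adjoint operator $Z^{1/2}H^{-1}Z^{1/2}$ therefore has no spectrum below $-1$, that is, $H^{-1}\ge-Z^{-1}$. Letting $R\to\infty$ gives $cH^{-1}\ge-P_-$. Consequently $W=1+cH^{-1}$ satisfies
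\[
P_+\le W\le\frac{a_*}{a_*-c}=B .
\]

Let $u\in\Dom K$ and $w=U_tu$. As $H^{-1}(K-c)w=Pw$, inequality (\ref{eq:parity}) gives
\[
\frac d{dt}\ip{Ww}{w}=-2\Re\ip{(K-c)w}{w}-2c\ip{Pw}{w}\le0 .
\]
Hence $\|w_+\|^2\le B\|u\|^2$. Since $\|w\|^2=2\|w_+\|^2-\ip{Pw}{w}$, equation (\ref{eq:double}) yields
\[
\Phi(t)^2\le2B+\Phi(2t).
\]
Now $C^2=2B+C$, so $r(t)=\max\{1,\Phi(t)/C\}$ satisfies $r(t)^2\le r(2t)$. By (ii), $r$ grows at most linearly. Iterating as in Theorem \ref{thm:gap} gives $r=1$.
\end{proof}

\begin{remark}
The rate $\nu_\kappa$ is largest at the critical friction $\gamma=2\sqrt\kappa$, where it equals $\sqrt\kappa$. Densities with respect to the equilibrium measure evolve by $e^{-tK^*}=Pe^{-tK}P$, so they obey the same bounds.
\end{remark}

\subsection{The eigenvalues below $\gamma/2$}\label{sec:eig}

In this subsection we suppose that $L$ has discrete spectrum, with non-zero eigenvalues $\lambda_1\le\lambda_2\le\cdots$. This is so when $M$ is compact, and also when $\kappa>0$ \cite{CZ}.

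We eliminate the odd part from the equation $Ku=zu$. For $0\le z\le c$ and even $u\in\CC$ put
\[
s_z(u)=(\gamma-z)\Bigl(\ip{(\gamma N-z)u}{u}+\|(\gamma N-z)^{-1/2}Du\|^2\Bigr).
\]
This makes sense because $Du$ is odd. The operator $N^{-1/2}D$ is closable on even functions, since its adjoint is defined on the smooth odd functions which are polynomial in $v$ and compactly supported in $x$. So the forms $s_z$ are closable and bounded below on $P_+\HH$. Their closures have a common domain $\QQ$, the completion of $P_+\CC$ for the norm $\|u\|+\|N^{1/2}u\|+\|N^{-1/2}Du\|$. Equation (\ref{eq:weak}) extends to $u\in\QQ$, with $y=(Du)_1$.

\begin{lemma}\label{lem:schur}
The map $u\mapsto u_+$ sends $\Dom K$ into $\QQ$, and restricts to an isomorphism from $\ker(K-z)$ onto the null space of $s_z$.
\end{lemma}

\begin{proof}
For $u\in\CC$ we have
\[
N^{-1/2}Du_+=\gamma N^{1/2}u_--N^{-1/2}(Ku)_- .
\]
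With (\ref{eq:energy}), this shows that $u\mapsto u_+$ extends continuously from $\Dom K$ to $\QQ$, and the identity persists. If $Ku=zu$ it reads $u_-=(\gamma N-z)^{-1}Du_+$.

Now take any $u_+\in\QQ$, define $u_-$ by this formula and put $u=u_++u_-$. For $\psi\in\CC$ we have
\[
(\gamma-z)\,\ip{u}{(\gamma N+D-z)\psi}=s_z(u_+,\psi_+),
\]
since the two terms containing $\psi_-$ cancel. As $\CC$ is a core for $K^*$, it follows that $u\in\ker(K-z)$ if and only if $s_z(u_+,\cdot)=0$.
\end{proof}

\begin{theorem}\label{thm:eig}
Assume $(R_\kappa)$ with $\kappa\in\R$, and that $L$ has discrete spectrum. The spectrum of $K$ in $\Re z<\gamma/2$ consists of finitely many positive eigenvalues $z_1\le z_2\le\cdots$, counted with multiplicity, and they have no Jordan blocks. The eigenvalue $z_k$ exists whenever $4\lambda_k<\gamma^2$. Whenever it exists,
\begin{equation}\label{eq:eig}
\lambda_k-\frac{2z_k}{2\gamma-z_k}\,(\lambda_k-\kappa)\le z_k(\gamma-z_k)\le\lambda_k .
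\end{equation}
\end{theorem}

\begin{proof}
This part of the spectrum lies in $[0,c)$ by Proposition \ref{prop:nonreal}. Let $0\le z<c$. For large $\lambda$ we have $F_\lambda>0$ on $[0,c]$, and $\HH_\lambda$ has finite codimension. By Proposition \ref{prop:real}, $K-z$ then has closed range. As $(K-z)P$ is self-adjoint, $K-z$ is invertible unless $z$ is an eigenvalue.

If $Ku=zu$ with $u\ne0$, then $\ip{Pu}{u}>0$ by (\ref{eq:parity}). Since $Pu\in\ker(K^*-z)$, the vector $u$ is not in the range of $K-z$. So there are no Jordan blocks.

Let $\sigma_1(z)\le\sigma_2(z)\le\cdots$ be the min--max values of $s_z$. They are continuous in $z$, because $s_z$ is continuous in $z$ for the norm of forms on $\QQ$. Let $z<z'\le c$. The quotient $(\gamma-z)/(\gamma n_k-z)$ is non-increasing in $z$ for odd $k$, and for all $k$
\[
(\gamma-z)(\gamma n_k-z)-(\gamma-z')(\gamma n_k-z')\ge(z'-z)(\gamma-z-z')>0 .
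\]
Hence each $\sigma_k$ is strictly decreasing on $[0,c]$.

A function $f$ in the span of the first $k$ non-constant eigenfunctions of $L$ lies in $\Dom K$ by Lemma \ref{lem:closure}, hence in $\QQ$. It satisfies $s_z(f)=\ip{Lf}{f}-z(\gamma-z)\|f\|^2$. Thus
\begin{equation}\label{eq:upper}
\sigma_k(z)\le\lambda_k-z(\gamma-z).
\end{equation}

Suppose next that $F_{\lambda_k}(z)>0$. Apply Lemma \ref{lem:key} with $\lambda=\lambda_k$, $p=\gamma-z$ and $q=2\gamma-z$, so that $z\Gamma<1$. For $u\in\QQ\cap\HH_{\lambda_k}$ put $E=p^{-1}\|(Du)_1\|^2+q\|u-u_0\|^2$. Then $\|u_0\|^2\le\Gamma E$, and so
\[
p^{-1}s_z(u)\ge E-z\|u_0\|^2\ge(1-z\Gamma)E\ge\frac{1-z\Gamma}{\Gamma+1/q}\,\|u\|^2 .
\]
The codimension of $\HH_{\lambda_k}$ is at most $k-1$. Therefore
\begin{equation}\label{eq:lower}
F_{\lambda_k}(z)>0\quad\Longrightarrow\quad\sigma_k(z)>0 .
\end{equation}

In particular $\sigma_k(0)>0$ for all $k$, and $\sigma_k>0$ on $[0,c]$ for large $k$. The essential spectrum of $s_z$ is thus positive, and the nullity of $s_z$ is the number of $k$ with $\sigma_k(z)=0$. By Lemma \ref{lem:schur}, $z_k$ is the zero of $\sigma_k$ in $(0,c)$, if there is one. By (\ref{eq:upper}) there is one when $\lambda_k<c^2$. At $z=z_k$, statements (\ref{eq:upper}) and (\ref{eq:lower}) give the two inequalities in (\ref{eq:eig}).
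\end{proof}

Since $z_k<\gamma/2$, the second inequality in (\ref{eq:eig}) gives $z_k\le2\lambda_k/\gamma$. Substituting this back, we get

\begin{corollary}
Under the same assumptions, if $4\lambda_k<\gamma^2$ then
\[
\Bigl|\frac{\gamma z_k}{\lambda_k}-1\Bigr|\le\frac{4(\lambda_k+|\kappa|)}{\gamma^2}.
\]
\end{corollary}

\subsection{The examples of the Gaussian line and the round sphere}

\subsubsection{Optimality of the constants}

\begin{definition}
A \emph{model space with parameter} $\omega^2$, $\omega>0$, is in case (G) a Riemannian product $M=\R\times M'$ with $V(x,x')=\omega^2x^2/2+V'(x')$, where $M'$ may be a point. In case (S) it is the round sphere of sectional curvature $\omega^2/n$.
\end{definition}

On a model space there is a real function $f$ of norm one with $Lf=\omega^2f$ and $D'^2f=0$. It is $\omega x$ in case (G), and a multiple of a linear coordinate in case (S). By (\ref{eq:low}), the orthonormal vectors $f$ and $D'f/\omega$ span an invariant plane, on which
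\begin{equation}\label{eq:plane}
K=\begin{pmatrix}0&\omega\\-\omega&\gamma\end{pmatrix},\qquad
P=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
The eigenvalues of this matrix are the roots of $z(\gamma-z)=\omega^2$. With $\delta^2=c^2-\omega^2$, we have $(K-c)^2=\delta^2$ on the plane, so that
\[
U_t=\cosh\delta t-\frac{\sinh\delta t}{\delta}\,(K-c).
\]
The symmetric matrix $PU_t$ has determinant $-1$ and trace $2S$, where $S=c\sinh(\delta t)/\delta$ is real. Hence
\begin{equation}\label{eq:model}
\Phi(t)\ge Y(t):=|S|+\sqrt{1+S^2}.
\end{equation}

The Gaussian line and the sphere with parameter $\kappa$ satisfy $(R_\kappa)$. We write $K_\kappa$ for the corresponding operator in each case.

\begin{proposition}\label{prop:sharp}
In Theorem \ref{thm:main} the rate $\nu_\kappa$ is optimal for every $\gamma$. So are the constant in (i) and, for $\gamma=2\sqrt\kappa$, the coefficient of $t$ in (ii). The constant in (iii) exceeds the optimal one by a factor less than $3.4$, and this factor tends to $1$ as $\gamma\to2\sqrt\kappa$. Furthermore, under $(R_\kappa)$,
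\[
\|e^{-tK}\|\le\tfrac54\,\|e^{-tK_\kappa}\|\qquad\text{for all }t\ge0\text{ and }\gamma\ge2\sqrt\kappa .
\]
\end{proposition}

\begin{proof}
Take $\omega^2=\kappa$. The matrix (\ref{eq:plane}) has an eigenvalue with real part $\nu_\kappa$. If $\gamma>2\sqrt\kappa$, then $e^{-\delta t}Y(t)$ tends to $c/\delta=\gamma/\sqrt{\gamma^2-4\kappa}$. If $\gamma=2\sqrt\kappa$, then $Y(t)/t$ tends to $\gamma$.

If $\gamma<2\sqrt\kappa$, the maximum of $Y$ is $\sqrt{(\omega+c)/(\omega-c)}$. This is at least $1$, and it equals $\sqrt{2B-1}$ when $B>4$. For $B=4$ we have $C<3.4$, and for $B\geq4$ the ratio $C/\sqrt{2B-1}$ decreases to $1$.

Finally, let $\gamma\ge2\sqrt\kappa$. By (\ref{eq:gap}),
\[
e^{ct}\|e^{-tK}\|\le1+2S=Y\,(1+Y^{-1}-Y^{-2})\le\tfrac54\,Y,
\]
and we conclude by (\ref{eq:model}) applied to $K_\kappa$.
\end{proof}

\begin{remark}
Consider case (G) with $\kappa=0$. The Gaussian line with parameter $\lambda_1$ has an eigenvalue with real part at most $\gamma/2$. On the circle of length $2\pi/\sqrt{\lambda_1}$ with constant $V$, the function $e^{i\sqrt{\lambda_1}(x+v/\gamma)}$ has eigenvalue $\lambda_1/\gamma$. So no friction chosen in terms of $\lambda_1$ alone guarantees a rate above $\sqrt{\lambda_1/2}$. The rate $\sqrt{\lambda_1/3}$ of Theorem \ref{thm:general} is within a factor $\sqrt{3/2}$ of this bound.
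\end{remark}

\subsubsection{The equality case}

We use Obata's theorem \cite{Obata}: a complete connected manifold of dimension at least two which carries a non-zero function with $\nabla^2f=-kfg$, $k>0$, is the round sphere of curvature $k$.

\begin{theorem}\label{thm:obata}
Assume $(R_\kappa)$ with $\kappa>0$. If $\gamma>2\sqrt\kappa$, then $K$ has an eigenvalue with real part $\nu_\kappa$ if and only if $(M,g,V)$ is a model space with parameter $\kappa$. If $\gamma\le2\sqrt\kappa$, it has one if and only if $(M,g,V)$ is a model space with some parameter $\omega^2\ge\kappa$.
\end{theorem}

\begin{proof}
The conditions are sufficient by (\ref{eq:plane}). Conversely, let $Ku=zu$ with $u\ne0$ and $\Re z=\nu_\kappa$. We first find a smooth non-constant function $f$ with
\begin{equation}\label{eq:affine}
Lf=\omega^2f,\qquad D'^2f=0 .
\end{equation}

Suppose that $z$ is real. By Proposition \ref{prop:nonreal} this is always so when $\gamma>2\sqrt\kappa$. Then $F_{\lambda_1}(z)\le0$ by Proposition \ref{prop:real}, whilst $z(\gamma-z)\le\kappa$. This forces $\lambda_1=\kappa$. The spectrum of $L$ is discrete \cite{CZ}, so there is an eigenfunction $f$ with eigenvalue $\kappa$. It satisfies $D'^2f=0$ by (\ref{eq:bochner}).

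Suppose that $z$ is not real, so that $\Re z=c$. Then $\ip{Pu}{u}=0$ by (\ref{eq:neutral}), whose proof applies to any $z$. So equality holds in (\ref{eq:parity}), and $u=u_0+u_1$. By hypoellipticity $u$ is smooth. The odd and even parts of $Ku=zu$ read
\[
(\gamma-z)u_1=D'u_0,\qquad -Du_1=zu_0 .
\]
Hence $u_0\ne0$, and (\ref{eq:low}) gives $Lu_0-D'^2u_0=|z|^2u_0$. Separating degrees, we get (\ref{eq:affine}) with $f=u_0$ and $\omega=|z|$.

In either case we may take $f$ real. In case (S), equation (\ref{eq:affine}) says $\nabla^2f=-\omega^2fg/n$, and Obata's theorem applies. In case (G) it says that $\nabla f$ is parallel. After scaling $f$, the flow of $\nabla f$ identifies $M$ isometrically with $\R\times f^{-1}(0)$, with $f=x$. The equation $Lx=\omega^2x$ then becomes $\partial_xV=\omega^2x$. So $(M,g,V)$ is a model space with parameter $\omega^2$, and $(R_\kappa)$ gives $\omega^2\ge\kappa$.
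\end{proof}

\end{document}
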